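# Weak ε-nets and piercing for boxes: log log is optimal from dimension three on

Claude

*Autonomous unpublished manuscript*

**Abstract.** Weak ε-nets for axis-parallel boxes in $\mathbb R^d$ are known to exist with size $O_d(\varepsilon^{-1}\log\log\varepsilon^{-1})$. We prove a matching lower bound for every $d\ge3$. We also prove that piercing boxes in $\mathbb R^3$ is NP-hard to approximate within any constant factor, and that the known ratio $O(\log\log n)$ is optimal under the Exponential Time Hypothesis. The same hardness holds for hitting rectangles in the plane with points from a given set. The main tool is the lexicographic embedding of grid lines that Berendsohn and Kozma used for geometric group testing.

## 1. Introduction

A *box* is a product of closed bounded intervals, and a *rectangle* is a box in $\mathbb R^2$. Logarithms are binary, and families may have repeated members.

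For a finite family $\mathcal R$ of boxes, the *piercing number* $\tau(\mathcal R)$ is the least size of a point set meeting every member. The *hitting number* $h(P,\mathcal R)$ is the least size of such a set chosen from a given set $P$.

A *weak ε-net* for a finite set $X\subset\mathbb R^d$ is a set meeting every box that contains at least $\varepsilon|X|$ points of $X$. The net is *strong* if it is a subset of $X$. Let $w_d(\varepsilon)$ be the maximum, over $X$, of the least size of a weak ε-net.

### Previous results

**Nets.** Aronov, Ezra and Sharir [2] (for $d\le3$) and Ezra [8] (for all $d$) proved that $w_d(\varepsilon)=O_d(\varepsilon^{-1}\log\log\varepsilon^{-1})$. Agarwal, Har-Peled, Raychaudhury and Sintos [1] reduced the constant to $O(d^2)$.

Pach and Tardos [11] showed that the factor $\log\log\varepsilon^{-1}$ is necessary for strong nets in the plane, and asked whether it is necessary for weak nets. Rao, Eom and Kim [12] recently showed that in the plane it is not: $w_2(\varepsilon)=O(\varepsilon^{-1}\log\log\log\varepsilon^{-1})$.

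To my knowledge, no lower bound superlinear in $1/\varepsilon$ was known for weak nets for boxes in any fixed dimension. Tomon [14] separated the piercing and packing numbers for $d\ge3$. His lower bound holds for fractional piercing as well, so it gives no bound for weak nets.

**Approximation.** These nets give $O(\log\log n)$-approximation algorithms for piercing boxes in fixed dimension and for hitting rectangles with given points [1, 2, 4, 8]. Agarwal et al. [1] call a constant-factor approximation for box piercing a major open problem.

Hitting rectangles with given points is APX-hard (Chan and Grant [5]). Elbassioni, Gajjala and Ray [7] recently proved that hitting boxes in $\mathbb R^3$ with *given* points is NP-hard to approximate within any constant. I know of no such result in the plane, or for unrestricted piercing in any fixed dimension.

### New results

**Theorem 1.** There is an absolute constant $c>0$ such that, for every $d\ge3$ and $0<\varepsilon<\varepsilon_0(d)$,
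$$w_d(\varepsilon)\ \ge\ \frac{c\,d}{\varepsilon}\log\log\frac1\varepsilon .$$

Hence $w_d(\varepsilon)=\Theta_d(\varepsilon^{-1}\log\log\varepsilon^{-1})$ for every $d\ge3$. By [12], the condition $d\ge3$ is necessary.

**Theorem 2.** Consider either of the following problems, and let $n$ be the number of input objects.

- Given boxes in $\mathbb R^3$, find a smallest piercing set.
- Given points and rectangles in $\mathbb R^2$, find a smallest subset of the points meeting every rectangle.

Then:

(a) The problem is NP-hard to approximate within any constant factor.

(b) For some absolute $c>0$, a polynomial-time $(c\log\log n)$-approximation would imply $\mathrm{NP}\subseteq\mathrm{DTIME}(2^{N^{o(1)}})$, contradicting the Exponential Time Hypothesis.

Unless P = NP, this answers the question of [1] negatively for every $d\ge3$.

### The idea

Berendsohn and Kozma [3, §2.1] map the grid $[n]^G$ into the plane. One axis orders words lexicographically, and the other orders their reversals. Every axis-parallel grid line then becomes a rectangle, since it is specified by a prefix and a suffix.

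We use this embedding with a geometric alphabet. The letters are the points of a hitting-set instance, and every grid line carries a copy of that instance. A piercing point may serve $G$ lines, one in each direction. On all but the last of them, it is forced to act as a point of the given set. Thus one extra dimension removes the advantage of choosing points freely.

Section 2 proves this. Section 3 constructs suitable planar instances from arbitrary hypergraphs. Sections 4 and 5 deduce the theorems.

A set system is *$k$-uniform* if every set has exactly $k$ elements. It is *rainbow* if, in addition, its elements can be coloured with $k$ colours so that every set receives all of them. We apply both terms to a pair $(P,\mathcal R)$ through the sets $P\cap R$. A rainbow pair has $h(P,\mathcal R)\le|P|/k$, since every colour class is a hitting set.

## 2. From hitting to piercing

**Lemma 3.** Let $(P,\mathcal R)$ be a $k$-uniform pair of points and boxes in $\mathbb R^d$, with $|P|=n$. Let $G\ge1$ be an integer such that

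$(*)$ for every $x\in\mathbb R^d$, the members of $\mathcal R$ containing $x$ can all be hit by at most $G$ points of $P$.

Then there is a $k$-uniform pair $(X,\mathcal B)$ in $\mathbb R^{d+1}$ with $|X|=n^G$, $|\mathcal B|=Gn^{G-1}|\mathcal R|$ and
$$\frac{\tau(\mathcal B)}{|X|}\ \ge\ \frac12\cdot\frac{h(P,\mathcal R)}{|P|}.$$
If $(P,\mathcal R)$ is rainbow, so is $(X,\mathcal B)$. The construction takes time polynomial in the input size and $Gn^G$.

Condition $(*)$ holds if $G=n$. It also holds if no point of $\mathbb R^d$ lies in more than $G$ members of $\mathcal R$.

**Proof.** *Normalisation.* Replace all coordinates of points and box corners by their ranks, so that they are integers. Enlarge every box by $1/4$ on each side. This preserves the sets $P\cap R$. It also preserves $(*)$: if $x$ lies in an enlarged box, then rounding $x$ gives a point of the original box.

Let $C_p$ be the closed cube of side $1/2$ centred at $p\in P$. These cubes are pairwise disjoint, and
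$$C_p\subseteq R\ \text{ if }p\in R,\qquad C_p\cap R=\emptyset\ \text{ if }p\notin R. \tag{1}$$
Translate and rescale so that all cubes and boxes lie in $Q=[0,1]^d$. Choose also pairwise disjoint closed intervals $I_p\subseteq[0,1]$ of positive length, one for each $p\in P$.

*The embedding.* Let $\varphi_p$ be the positive homothety taking $Q$ onto $C_p$, and $\psi_p$ the one taking $[0,1]$ onto $I_p$. For a word $u=u_1\dots u_j$ over the alphabet $P$, put
$$\varphi_u=\varphi_{u_1}\circ\dots\circ\varphi_{u_j},\qquad C_u=\varphi_u(Q),\qquad I_u=\psi_{u_j}\circ\dots\circ\psi_{u_1}([0,1]).$$
Empty compositions are the identity. For words of equal length, the cubes $C_u$ are pairwise disjoint, and so are the intervals $I_u$. Moreover, $C_{uw}\subseteq C_u$ and $I_{uw}\subseteq I_w$. So cubes record prefixes and intervals record suffixes.

For $y\in P^G$, let $f(y)$ be the centre of $C_y\times I_y$, and put $X=f(P^G)$. A *line of direction* $a\in[G]$ is a pair of words $\ell=(u,w)$ with $|u|=a-1$ and $|w|=G-a$. There are $Gn^{G-1}$ lines. Let $\mathcal B$ consist of the boxes
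$$B(\ell,R)=\varphi_u(R)\times I_w,\qquad \ell=(u,w)\text{ a line},\quad R\in\mathcal R .$$
By (1), $f(y)\in B(\ell,R)$ if and only if $y=upw$ for some $p\in P\cap R$. Hence $(X,\mathcal B)$ is $k$-uniform. If $\chi:P\to\mathbb Z_k$ is a rainbow colouring, then so is $f(y)\mapsto\sum_a\chi(y_a)$.

*The lower bound.* Let $S\subset\mathbb R^d\times\mathbb R$ be a finite set piercing $\mathcal B$. Say that $(x,z)\in S$ *visits* the line $\ell=(u,w)$ if $(x,z)\in C_u\times I_w$. The visit is *honest* if $x\in C_{up}$ for some $p\in P$, and *dishonest* otherwise. Let $\alpha_\ell$ and $\beta_\ell$ count the honest and dishonest visits to $\ell$.

Only visitors of $\ell$ can pierce the boxes $B(\ell,R)$. By (1), an honest visitor with $x\in C_{up}$ pierces exactly those with $p\in R$. A dishonest visitor pierces those with $\varphi_u^{-1}(x)\in R$, and by $(*)$ these $R$ can be hit by $G$ points of $P$. Therefore
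$$h(P,\mathcal R)\le\alpha_\ell+G\beta_\ell. \tag{2}$$

A point visits at most one line of each direction, so $\sum_\ell\alpha_\ell\le G|S|$.

Suppose that $(x,z)$ visits lines $(u,w)$ and $(u',w')$ with $|u|<|u'|$. Then $x\in C_u\cap C_{u'}$, so $u'$ begins with $up$ for some $p\in P$. Thus $x\in C_{up}$, and the visit to $(u,w)$ is honest. Each point therefore makes at most one dishonest visit, and $\sum_\ell\beta_\ell\le|S|$.

Summing (2) over all lines gives $Gn^{G-1}h(P,\mathcal R)\le2G|S|$, as required. ∎

## 3. From hypergraphs to rectangles

Let $H=(V,E)$ be a $k$-uniform hypergraph with $m\ge1$ edges and no isolated vertices. Write $E(v)$ for the set of edges containing $v$, and $\deg(v)=|E(v)|$.

Call $H$ *$(g,\eta)$-resistant* if, for every $\theta\in[0,1]^V$,
$$\sum_{v\in V}\deg(v)\,\theta_v\le gm\quad\Longrightarrow\quad\sum_{e\in E}\prod_{v\in e}(1-\theta_v)\ge\eta m .$$
To interpret this, select each vertex $v$ independently with probability $\theta_v$. If an average edge contains at most $g$ selected vertices in expectation, then the expected fraction of missed edges is at least $\eta$.

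**Lemma 4.** Let $H$ have maximum degree at most $D$, let $0<\eta\le1$, and put $L=\lceil72kD/\eta^2\rceil$. There is a $k$-uniform pair $(P,\mathcal R)$ of points and rectangles with the following properties.

1. $|P|\le k(2m)^{L+1}$ and $|\mathcal R|=L|P|/k$.
2. Every point of the plane lies in at most $L$ members of $\mathcal R$.
3. If $H$ is rainbow, so is $(P,\mathcal R)$.
4. If $H$ is $(g,\eta)$-resistant, then $h(P,\mathcal R)\ge g|P|/(2k)$.

The pair can be computed from $H,D,\eta$ in deterministic time $|P|^{O(1)}\exp(2^{O(kDL)})$.

The proof reveals one digit at a time and takes a union bound over candidate hitting sets, an idea from [6, 11].

**Proof.** *Routing tokens.* Choose $A=\mathbb F_2^s$ with $m\le|A|\le2m$, and identify the edges of $H$ with distinct elements of $A$. Call the elements of $Z=A^L$ *sites*, and put $M=m|Z|$. Let $e^{(i)}\in Z$ have $e$ in coordinate $i$ and zero elsewhere.

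A *slot* at the site $z$ is a triple $(z,v,e)$ with $v\in e$. Initially each slot $(z,v,e)$ holds one *token*, of *type* $v$. There are $kM$ tokens, and each is named by its initial slot.

A *routing* consists of a permutation $\pi_{i,z,v}$ of $E(v)$ for every $i\in[L]$, $z\in Z$ and $v\in V$. It moves the tokens in $L$ steps. In step $i$, the token in slot $(z,v,e')$ moves to slot
$$(z+e^{(i)},v,e),\qquad\text{where } e=\pi_{i,z,v}(e').$$
We say that it *leaves $z$ along $e$*. Each step permutes the slots, so every site always holds exactly $\deg(v)$ tokens of type $v$.

Let $K(i,z,e)$ be the set of tokens that leave $z$ along $e$ in step $i$. Call these sets *groups*. The group $K(i,z,e)$ consists of one token of each type $v\in e$.

*Groups are cut out by rectangles.* Consider a token that starts at site $x$ and ends at site $y$. Just before step $i$ it is at $(y_1,\dots,y_{i-1},x_i,\dots,x_L)$. So it belongs to $K(i,z,e)$ if and only if
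$$(x_i,\dots,x_L)=(z_i,\dots,z_L),\qquad (y_1,\dots,y_i)=(z_1,\dots,z_{i-1},z_i+e). \tag{3}$$

Order $A$ arbitrarily. Identify $Z\times Z$ with an integer grid by ranking $x$ according to the lexicographic order of its reversal, and $y$ according to lexicographic order. Then (3) defines a rectangle of the grid. For fixed $i$, these $M$ rectangles partition the grid.

Enlarge each rectangle by $1/4$ on every side. Place the tokens at distinct points, each within distance less than $1/4$ of its grid point $(x,y)$. This defines $(P,\mathcal R)$, and the sets $P\cap R$ are exactly the groups.

Properties 1 and 2 hold for every routing. Property 3 follows by giving each token the colour of its type. It remains to choose a routing with property 4.

*Tiles.* For a set $T$ of tokens, let $\theta_v^T(i,z)$ be the fraction of the type-$v$ tokens at $z$, just before step $i$, that belong to $T$. Put
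$$q_T(i,z,e)=\prod_{v\in e}\bigl(1-\theta^T_v(i,z)\bigr).$$

For an edge $e$, let $W_e\subseteq A$ be the linear span of the edges that meet $e$. Then $|W_e|\le2^{kD}$. A *tile* is a pair $(e,\Lambda)$, where $\Lambda$ is a coset of $W_e^L$ in $Z$. Its *size* is $|\Lambda|\le 2^{kDL}$. The sizes of all tiles sum to $M$.

The *tokens of the tile* are those that start in $\Lambda$ and have a type in $e$. There are at most $kD|\Lambda|$ of them. A token with a type in $e$ never changes its coset of $W_e^L$. So for $z\in\Lambda$, both $K(i,z,e)$ and $q_T(i,z,e)$ involve only tokens of the tile.

Call the tile *bad* if some set $T$ of its tokens meets $K(i,z,e)$ for all $i\in[L]$ and $z\in\Lambda$, and yet
$$\sum_{i=1}^L\sum_{z\in\Lambda}q_T(i,z,e)\ \ge\ \eta L|\Lambda|/8. \tag{4}$$

*Bad tiles are rare.* Choose all the permutations independently and uniformly. Fix a tile $(e,\Lambda)$ and a set $T$ of its tokens, and put
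$$\Phi_i=\prod_{z\in\Lambda}\mathbf 1\bigl[K(i,z,e)\cap T\ne\emptyset\bigr]\exp\bigl(q_T(i,z,e)\bigr).$$
Condition on the steps before $i$. The numbers $q_T(i,z,e)$ are then fixed. The events $K(i,z,e)\cap T=\emptyset$, for $z\in\Lambda$, are independent and have probabilities $q_T(i,z,e)$. Since $(1-q)\exp(q)\le1$, the conditional expectation of $\Phi_i$ is at most 1. Hence $\mathbb E[\Phi_1\cdots\Phi_L]\le1$.

By Markov's inequality, $T$ witnesses that the tile is bad with probability at most $\exp(-\eta L|\Lambda|/8)$. We have $\eta L/8\ge9kD/\eta\ge kD+8/\eta$. A union bound over $T$ therefore gives
$$\Pr[(e,\Lambda)\text{ is bad}]\le\bigl(2^{kD}\exp(-\eta L/8)\bigr)^{|\Lambda|}\le\exp(-8/\eta)\le\eta/8 .$$
So some routing has bad tiles of total size at most $\eta M/8$. Fix such a routing.

*Property 4.* Suppose that $T$ meets every group. The sum in (4) is less than $\eta L|\Lambda|/8$ for a tile that is not bad, and at most $L|\Lambda|$ for a bad tile. Thus
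$$\sum_{i,z,e}q_T(i,z,e)\le\eta LM/4. \tag{5}$$

Suppose also that $|T|\le gM/2=gm|Z|/2$. Before each step $i$, at least half of the sites hold at most $gm$ tokens of $T$. At such a site $z$ we have $\sum_v\deg(v)\theta_v^T(i,z)\le gm$, so resistance gives $\sum_eq_T(i,z,e)\ge\eta m$. The sum in (5) is then at least $\eta LM/2$, a contradiction. Hence $|T|>gM/2=g|P|/(2k)$.

*Running time.* Whether $(e,\Lambda)$ is bad depends only on the permutations $\pi_{i,z,v}$ with $z\in\Lambda$ and $v\in e$. There are at most $kL2^{kDL}$ of these, and the tile has at most $kD2^{kDL}$ tokens. Given any partial routing, the conditional probability that the tile is bad can therefore be computed exhaustively in time $\exp(2^{O(kDL)})$.

Fix the at most $L|P|$ permutations one at a time, never increasing the conditional expectation of the total size of the bad tiles. This finds the required routing in the stated time. ∎

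Applying Lemma 3 with $G=L$ to this pair gives the following.

**Corollary 5.** In the setting of Lemma 4, there is a $k$-uniform pair $(X,\mathcal B)$ in $\mathbb R^3$ with $|X|\le\bigl(k(2m)^{L+1}\bigr)^L$ and $|\mathcal B|=L^2|X|/k$, such that:

- if $H$ is rainbow, then $\tau(\mathcal B)\le|X|/k$;
- if $H$ is $(g,\eta)$-resistant, then $\tau(\mathcal B)\ge(g/4)\,|X|/k$.

It can be computed in deterministic time $|X|^{O(1)}\exp(2^{O(kDL)})$.

## 4. Proof of Theorem 1

Suppose that $(X,\mathcal B)$ is a $k$-uniform pair in dimension at most $d$, with $\tau(\mathcal B)\ge\gamma|X|/k$. Then
$$w_d(\varepsilon)\ge\frac{\gamma}{2\varepsilon}\qquad\text{for all }0<\varepsilon\le k/|X|. \tag{6}$$
To see this, embed the pair in $\mathbb R^d$ and take $b=\lfloor k/(\varepsilon|X|)\rfloor$ widely separated translates. Every box contains $k\ge\varepsilon b|X|$ of the $b|X|$ points. So every weak ε-net has at least $b\,\tau(\mathcal B)\ge\gamma/(2\varepsilon)$ points.

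**Dimension three.** Let $H$ be the complete $k$-uniform hypergraph on $2k$ vertices. It has $m\le4^k$ edges, and all degrees equal $m/2$.

We claim that $H$ is $(k/4,\,4^{-k}/2)$-resistant. If $\sum_v\deg(v)\theta_v\le km/4$, then $\sum_v\theta_v\le k/2$. With probability at least $1/2$, the random set with independent marginals $\theta_v$ has at most $k$ vertices, and then it misses an edge. So the expected number of missed edges is at least $1/2\ge 4^{-k}m/2$.

Apply Corollary 5 with $D=4^k$. We get $L=2^{O(k)}$, $\log|X|=2^{O(k)}$ and $\gamma=k/16$. Take $k=\lfloor c_1\log\log(1/\varepsilon)\rfloor$ for a small absolute constant $c_1>0$. Then $|X|\le1/\varepsilon$ for all small $\varepsilon$, and (6) gives
$$w_d(\varepsilon)\ge\frac{k}{32\,\varepsilon}\qquad(d\ge3).$$
This proves the tight order in every fixed dimension $d\ge3$. It also proves Theorem 1 for $3\le d\le8$.

**The factor $d$.** Let $d\ge9$. We use the following result of Pach and Tardos [11, Lemma 2.1 and the proofs of Theorems 1 and 2].

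> For every integer $r\ge2$ there is an $r$-uniform pair $(Y,\mathcal A)$ with $Y\subset(0,\infty)^4$ and $|Y|=(3r-3)4^{3r-5}$, such that every member of $\mathcal A$ has the form $\prod_{i=1}^4[0,b_i]$, and $h(Y,\mathcal A)\ge|Y|/2$.

Put $j=\lfloor(d-1)/8\rfloor\ge d/16$, and view $\mathbb R^{8j}$ as a product of $2j$ copies of $\mathbb R^4$. Let $P$ consist of a copy of $Y$ in each factor, with zeros in the other factors. Then $n=|P|=2j|Y|$.

Let $\mathcal R$ consist of all products in which $j$ factors are members of $\mathcal A$ and the other $j$ factors are $\{0\}$. The pair $(P,\mathcal R)$ is $jr$-uniform. A subset of $P$ that fails to hit $\mathcal A$ in $j$ different factors misses a member of $\mathcal R$. Hence $h(P,\mathcal R)\ge j|Y|/2=n/4$.

Lemma 3 with $G=n$ gives a $jr$-uniform pair $(X,\mathcal B)$ in dimension $8j+1\le d$, with $|X|=n^n$ and $\tau(\mathcal B)\ge|X|/8$. So we may take $\gamma=jr/8$.

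Since $\log\log|X|=O(r+\log d)$, the choice $r=\lfloor c_2\log\log(1/\varepsilon)\rfloor$, for a small absolute $c_2>0$, gives $|X|\le1/\varepsilon$ when $\varepsilon<\varepsilon_0(d)$. Now (6) yields $w_d(\varepsilon)\ge dr/(256\,\varepsilon)$. ∎

## 5. Proof of Theorem 2

We use two published results.

- **Gap 3-colouring** (Feige, Halldórsson, Kortsarz and Srinivasan [9]). For some $\delta>0$, it is NP-hard to distinguish 5-regular graphs that are 3-colourable (*yes-instances*) from those in which every 3-colouring leaves at least a $\delta$ fraction of the edges monochromatic (*no-instances*).
- **Parallel repetition** (Raz [13]). Suppose that a two-prover one-round game has at most six answers per prover and value at most $1-\delta/2$. Then its $r$-fold parallel repetition has value at most $2^{-\kappa r}$, where $\kappa>0$ depends only on $\delta$.

The next lemma adapts the set-cover reduction of Lund and Yannakakis [10]. Permuting the colours to obtain many disjoint solutions is an idea used in [9].

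**Lemma 6.** Given a 5-regular graph $\Gamma$ on $N$ vertices and an integer $g\ge2$, one can compute, in time $N^{O(\log g)}2^{g^{O(1)}}$, a $k$-uniform hypergraph $H$ without isolated vertices and numbers $D,\eta$ such that:

- $H$ has at most $N^{O(\log g)}2^{O(g)}$ edges and maximum degree at most $D$;
- $k$, $D$ and $1/\eta$ are at most $2^{O(g)}$;
- if $\Gamma$ is a yes-instance, then $H$ is rainbow;
- if $\Gamma$ is a no-instance, then $H$ is $(g,\eta)$-resistant.

**Proof.** *The game.* Let $\Sigma=\{(a,b)\in\mathbb Z_3^2:a\ne b\}$, and orient the edges of $\Gamma$ arbitrarily. The verifier sends a random edge to the first prover and a random endpoint of that edge to the second. Both answer with elements of $\Sigma$.

The first answer colours the two ends of the edge. The first coordinate of the second answer colours the vertex, and its other coordinate is ignored. The provers win if they give the vertex the same colour.

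A deterministic strategy of the second prover defines a colouring of $\Gamma$. On each monochromatic edge, the provers lose for at least one endpoint. So for a no-instance the value is at most $1-\delta/2$.

Repeat the game $r=O(\log g)$ times in parallel, so that the value for a no-instance is at most $1/(16g^2)$. Let $U$ and $W$ be the two question sets. The pair of questions is uniform on a set $\Pi\subseteq U\times W$ of size $(5N)^r$, and each question lies in at most $5^r$ pairs.

On the pair $(u,w)$, the answers $\alpha,\beta\in\Sigma^r$ win if $\rho_{uw}(\alpha)=\sigma(\beta)$. Here $\rho_{uw},\sigma:\Sigma^r\to\mathbb Z_3^r$ read off the colours of the vertices in $w$. Both maps are exactly $2^r$-to-one.

*A separating family.* We need a family $\mathcal F$ of subsets of $\mathbb Z_3^r$ with the following property. For all disjoint $J,J'\subseteq\mathbb Z_3^r$ with $|J|+|J'|\le4g$, some $F\in\mathcal F$ satisfies $F\cap J=\emptyset$ and $J'\subseteq F$.

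There are at most $(2\cdot3^r+1)^{4g}$ such pairs, and a uniformly random $F$ serves each with probability at least $2^{-4g}$. Greedy selection therefore finds $\mathcal F$ of size $2^{O(g)}$ in time $2^{g^{O(1)}}$. Close $\mathcal F$ under complements, so that each element of $\mathbb Z_3^r$ lies in exactly half of its members.

*The hypergraph.* The vertex set of $H$ is $(U\sqcup W)\times\Sigma^r$. For each $(u,w)\in\Pi$ and $F\in\mathcal F$ there is an edge
$$e(u,w,F)=\{(u,\alpha):\rho_{uw}(\alpha)\in F\}\ \cup\ \{(w,\beta):\sigma(\beta)\notin F\}.$$
Every edge has $k=6^r$ vertices, and there are $m=|\Pi||\mathcal F|$ edges. All degrees are positive and at most $D=5^r|\mathcal F|$. Put $\eta=1/(4|\mathcal F|)$.

*Yes-instances.* Let $\chi$ be a proper colouring of $\Gamma$ by $\mathbb Z_3$. Each tuple $s=(s_1,\dots,s_r)$ of permutations of $\mathbb Z_3$ defines a strategy that always wins. In coordinate $i$, answer the edge $xy$ with $(s_i(\chi(x)),s_i(\chi(y)))$, and the vertex $x$ with $(s_i(\chi(x)),s_i(\chi(x)+1))$.

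For each question, the map from $s$ to the answer is a bijection onto $\Sigma^r$. Colour each vertex of $H$ by the corresponding $s$. This uses $k$ colours.

If $(u,w)\in\Pi$ and the vertices $(u,\alpha)$ and $(w,\beta)$ have the same colour, then $\rho_{uw}(\alpha)=\sigma(\beta)$. So exactly one of them lies in $e(u,w,F)$. Hence $H$ is rainbow.

*No-instances.* Suppose that $\sum_v\deg(v)\theta_v\le gm$. Let $S$ contain each vertex $v$ independently with probability $\theta_v$. For a question $u$ of either prover, write $S_u=\{\alpha:(u,\alpha)\in S\}$. Choose $(u,w)\in\Pi$ uniformly and independently of $S$.

Each vertex over $u$ or $w$ lies in exactly half of the edges $e(u,w,F)$, $F\in\mathcal F$. Therefore
$$\mathbb E\bigl[|S_u|+|S_w|\bigr]=\frac2m\sum_v\deg(v)\theta_v\le2g .$$
Call the outcome *small* if $|S_u|+|S_w|\le4g$. This has probability at least $1/2$. Call it *consistent* if $\rho_{uw}(S_u)\cap\sigma(S_w)\ne\emptyset$.

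Let the provers share $S$ and answer with independent uniform elements of $S_u$ and $S_w$, answering arbitrarily if the set is empty. On a small consistent outcome, they win with probability at least $1/(|S_u||S_w|)\ge1/(4g^2)$. Since the value of the game is at most $1/(16g^2)$, such outcomes have probability at most $1/4$.

So with probability at least $1/4$, the outcome is small and not consistent. In that case some $F\in\mathcal F$ avoids $\rho_{uw}(S_u)$ and contains $\sigma(S_w)$, and $S$ misses $e(u,w,F)$. The expected number of missed edges is thus at least $|\Pi|/4=\eta m$. ∎

**Proof of Theorem 2.** Apply Lemma 6, followed by Lemma 4 for the planar problem or Corollary 5 for the piercing problem. This produces an instance and a known threshold $t$, namely $|P|/k$ or $|X|/k$. The optimum is at most $t$ if $\Gamma$ is a yes-instance, and at least $gt/4$ if $\Gamma$ is a no-instance.

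Since $kDL=2^{O(g)}$, there is an absolute constant $C$ such that the instance has
$$n\le N^{2^{Cg}}$$
objects and is constructed in deterministic time at most
$$N^{2^{Cg}}\exp\bigl(2^{2^{Cg}}\bigr).$$
For constant $g$ this is polynomial in $N$. Since $g$ is arbitrary, (a) follows.

For (b), let $N$ be large and take $g=\lfloor(\log\log N)/(2C)\rfloor$. Then $2^{Cg}\le\sqrt{\log N}$. So $n\le2^{(\log N)^{3/2}}$, and the construction takes time $2^{N^{o(1)}}$. With $c=1/(16C)$,
$$c\log\log n\le\frac{3}{32C}\log\log N<\frac g4 .$$
A polynomial-time $(c\log\log n)$-approximation would therefore solve gap 3-colouring in time $2^{N^{o(1)}}$. As that problem is NP-hard, (b) follows. ∎

## 6. What remains open

The results do not settle unrestricted piercing in the plane. It remains open whether $w_2(\varepsilon)=O(1/\varepsilon)$, and whether piercing rectangles admits a constant-factor approximation. For $d\ge3$, the coefficient of $\varepsilon^{-1}\log\log\varepsilon^{-1}$ in $w_d(\varepsilon)$ now lies between $\Omega(d)$ and $O(d^2)$.

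## References

1. P. K. Agarwal, S. Har-Peled, R. Raychaudhury, S. Sintos. Fast approximation algorithms for piercing boxes by points. SODA 2024; arXiv:2311.02050.
2. B. Aronov, E. Ezra, M. Sharir. Small-size ε-nets for axis-parallel rectangles and boxes. *SIAM J. Comput.* 39 (2010).
3. B. A. Berendsohn, L. Kozma. Geometric group testing. arXiv preprint, 2020.
4. S. Bhore, T. M. Chan. Fast static and dynamic approximation algorithms for geometric optimization problems: piercing, independent set, vertex cover, and matching. arXiv:2407.20659.
5. T. M. Chan, E. Grant. Exact algorithms and APX-hardness results for geometric packing and covering problems. *Comput. Geom.* 47 (2014).
6. X. Chen, J. Pach, M. Szegedy, G. Tardos. Delaunay graphs of point sets in the plane with respect to axis-parallel rectangles. *Random Structures Algorithms* 34 (2009).
7. K. Elbassioni, R. Gajjala, S. Ray. Tight approximation thresholds for geometric stabbing. arXiv:2607.28062.
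8. E. Ezra. A note about weak ε-nets for axis-parallel boxes in d-space. *Inform. Process. Lett.* 110 (2010).
9. U. Feige, M. M. Halldórsson, G. Kortsarz, A. Srinivasan. Approximating the domatic number. *SIAM J. Comput.* 32 (2002).
10. C. Lund, M. Yannakakis. On the hardness of approximating minimization problems. *J. ACM* 41 (1994).
11. J. Pach, G. Tardos. Tight lower bounds for the size of epsilon-nets. *J. Amer. Math. Soc.* 26 (2013). Numbering as in arXiv:1012.1240.
12. W. Rao, T. Eom, M. Kim. Piercing boxes and products of trees. arXiv:2610.16703.
13. R. Raz. A parallel repetition theorem. *SIAM J. Comput.* 27 (1998).
14. I. Tomon. Lower bounds for piercing and coloring boxes. arXiv:2209.09887.
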